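\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\slim}{s-lim}
\def\I{\mathbf 1}\def\cH{\mathcal H}\def\cK{\mathcal K}\def\cF{\mathcal F}
\def\cT{\mathcal T}\def\cL{\mathcal L}\def\cE{\mathcal E}\def\bN{\mathbf N}
\def\R{\mathbb R}
\newtheorem{theore}{Theorem}
\newtheorem{Def}{Definition}
\newtheorem{proposit}{Proposition}
\newtheorem{Rem}{Remark}
\newtheorem{Lem}{Lemma}
\newtheorem{Con}{Condition}

\begin{document}
\title{Many-body problem on noncompact two-point homogeneous spaces,
asymptotic completeness and the motion of bound clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ quantum particles with central pair interactions on a real, complex, quaternion or Cayley hyperbolic space. For every $N$, arbitrary masses and exponentially decreasing potentials, including the Coulomb one, we prove asymptotic completeness at all energies and the absence of singular continuous spectrum. Outside a closed countable set of energies, a bound cluster is shown to be exponentially localized and to move as a free particle with an analytic dispersion law.
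\end{abstract}

\section{Introduction}\label{intro}

Our aim is to describe the large time behavior of every state of the quantum $N$-body problem on a noncompact two-point homogeneous space $Q$ other than the Euclidean one. Thus $Q$ is a real, complex or quaternion hyperbolic space of real dimension at least two, or the Cayley hyperbolic plane.

Let $d$ be the distance on $Q$, $o\in Q$ a fixed point, and $d_{ij}=d(x_i,x_j)$. The Hamiltonian acts in $\cH=L^2(Q^N)$ and is the form sum
\begin{equation}\label{Ham}
H=\sum_{i=1}^N\Bigl(c_0-\frac1{2m_i}\triangle_i\Bigr)+\sum_{i<j}V_{ij}(d_{ij}),\qquad m_i>0.
\end{equation}
The constant $c_0$ has no effect on the dynamics, and we take it large. Our only assumption is the following.

\begin{Con}\label{pot}
The potentials are real, and for some $\kappa\in(0,1]$ the functions $e^{2\kappa d(x,o)}|V_{ij}(d(x,o))|$ are form bounded with respect to $-\triangle$ on $Q$ with relative bound zero.
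\end{Con}

This rate of decrease is the natural one in negative curvature. In particular, the Coulomb potential $e_ie_j(\coth d-1)$ of the Lobachevski space is admissible for all charges $e_i$.

For a nonempty subsystem $D\subset\{1,\dots,N\}$ let $H_D$ be its Hamiltonian in $\cH_D=L^2(Q^D)$ and $r_D=\max_{i,j\in D}d_{ij}$ its diameter. We omit the index for the whole system. The mass center cannot be removed, so we define bound states geometrically, as in \cite{Ruelle}. A state $\psi\in\cH_D$ is {\it bound} if
\begin{equation}\label{bound}
\lim_{R\to\infty}\sup_{t\in\R}\|\I(r_D\ge R)e^{-itH_D}\psi\|=0 .
\end{equation}
Here and below $\I(\cdot)$ denotes a characteristic function or a spectral projection. Bound states form a closed subspace $\cH_D^b$. It contains the subspace $\cH_D^{pp}$ spanned by the eigenvectors of $H_D$, which we call {\it resting} states. The elements of $\cH_D^m=\cH_D^b\ominus\cH_D^{pp}$ are {\it moving} bound states.

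Our main result, theorem \ref{main}, states that $H$ has no singular continuous spectrum and that the wave operators give the decomposition
\begin{equation}\label{AC}
\cH=\bigoplus\Omega^{\pm}\bigl(\cH^{pp}_{D_0}\otimes\cH^m_{D_1}\otimes\dots\otimes\cH^m_{D_k}\bigr).
\end{equation}
The sum is over all ways of dividing the particles into a possibly empty set $D_0$ and $k\ge0$ unordered nonempty clusters. So every state breaks up into freely moving bound clusters, with at most one cluster left behind. Nothing is assumed about the strength of the interaction or the spectra of subsystems.

Shchepetilov \cite{Sh1} expressed the two-body Hamiltonian through a radial operator and invariant operators on the isometry group, and showed that no choice of a mass center dividing the distance in a fixed ratio separates the radial variable. The algebra of these operators and some exact series of levels on spheres were found in \cite{Sh2}, \cite{Sh3}; see also \cite{ShBook}, \cite{KSB}. Many-body methods were applied to the Laplacian on products of hyperbolic spaces and on symmetric spaces of higher rank in \cite{MV1}, \cite{MV2}, where there are no pair interactions. We know of no earlier completeness theorem for the operator (\ref{Ham}) with $N\ge3$.

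In Euclidean space asymptotic completeness is the theorem of Sigal and Soffer \cite{SS}; see also \cite{Graf}, \cite{Der}. Its proofs rely on Galilei invariance, by which the energy of a bound cluster is a quadratic function of its momentum. On $Q$ this function is unknown, and it may be an eigenvalue embedded in the continuous spectrum. The same difficulty occurs for Euclidean particles with nonquadratic kinetic energy, see \cite{BS} for a three-body result and \cite{EMR} for the analyticity of embedded two-body eigenvalues.

What replaces Galilei invariance is the exponential growth of volume. The wave of an outgoing cluster spreads over an exponentially large area. By the uncertainty principle its interaction with another particle is then exponentially small, {\it wherever that particle is}. We measure the spreading by an operator $\ell$, similar to those used for one particle in \cite{FH}, \cite{Bouclet}. This estimate is combined with the incoming and outgoing states of Enss \cite{Enss}, a Mourre estimate \cite{Mourre}, and an analytic distortion in the sense of \cite{Hun}, applied to the energies of all clusters simultaneously.

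The plan is as follows. In section \ref{reduction} we decompose $H$ over the representations of the isometry group. Section \ref{aux} contains auxiliary estimates. In section \ref{regular} we formulate a regularity condition, which is proved by induction on $N$. Assuming it for all proper subsystems, we show in section \ref{confinement} that a state which emits no clusters is bound, and continue the resolvent analytically in section \ref{continuation}. The induction is closed in section \ref{bands}. Asymptotic completeness is obtained in section \ref{completeness}. In section \ref{centermass} we return to the mass center concept.

\section{Invariant operators and the total momentum}\label{reduction}

Let $G$ be the identity component of the isometry group, $K$ the stationary subgroup of $o$, and $G=\bN AK$ an Iwasawa decomposition, $A=\{a_u=\exp u\Lambda\}$. Let $M$ be the centralizer of $A$ in $K$, and let $k_0\in K$ satisfy $k_0a_uk_0^{-1}=a_{-u}$. We normalize the metric and $\Lambda$ so that the geodesic $a_uo$ has unit speed and $\delta_u\nu=a_u\nu a_{-u}$ multiplies the root spaces of $\bN$ by $e^u$ and $e^{2u}$. The second root space is absent in the real case. The dilation $\delta_u$ multiplies the Carnot norm $|\nu|$ by $e^u$ and the Haar measure by $e^{2\rho u}$, where $\rho>0$. In the coordinates $x=\nu a_uo$ the volume on $Q$ is $e^{-2\rho u}d\nu\,du$.

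Let $\varpi$ be the natural representation of $G$ in $\cK=L^2(Q^{N-1})$. We identify $\psi\in\cH$ with the $\cK$-valued function $\psi(g)(\xi)=\psi(go,g\xi)$, $\xi\in Q^{N-1}$, on $G$. It satisfies $\psi(gk)=\varpi(k)^{-1}\psi(g)$ for $k\in K$. The diameter $r$ acts as a multiplication operator in $\cK$. Define the plane waves
$$
\cE_\lambda(\nu a_uk)=e^{(\rho+i\lambda)u}\varpi(k)^{-1},
$$
and let $p_\sigma$, $\sigma\in\hat M$, be the isotypic projections of $\varpi|_M$. We call an operator {\it invariant} if it commutes with $G$. Applied to each $K$-type in $\cK$, the Plancherel theorem takes the following form.

\begin{theore}[\cite{HC}, \cite{Camp}; see also \cite{Knapp}]
There are positive real analytic functions $\mu_\sigma$ on $(0,\infty)$ such that
\begin{equation}\label{Fourier}
\hat\psi(\lambda,\nu)=\sum_\sigma\mu_\sigma(\lambda)^{1/2}p_\sigma\int_G\cE_\lambda(k_0^{-1}\nu^{-1}g)^*\psi(g)\,dg
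\end{equation}
defines a partial isometry of $\cH$ onto $L^2((0,\infty)\times\bN;\cK)$. Its kernel is $\bigoplus_\pi\cH_\pi\otimes\cK_\pi$, where $\pi$ runs over the discrete series and $\cK_\pi=(\cH_\pi^*\otimes\cK)^K$. A bounded invariant operator $Y$ acts by operators $Y(\lambda)$ in $\cK$ and $Y(\pi)$ in $\cK_\pi$. The same holds with $(-\infty,0)$ instead of $(0,\infty)$. Each $K$-type occurs in finitely many $\pi$, with finite multiplicity.
\end{theore}

We call $Y(\lambda)$ and $Y(\pi)$ the {\it fibers} of $Y$. Let $X_0=-i\,d\varpi(\Lambda)$, and let $X_k$, $k\ge1$, correspond in the same way to a basis of the Lie algebra of $\bN$ orthonormal at $o$. Applying $\triangle_1$ to a plane wave, we find
\begin{equation}\label{fiber}
H(\lambda)=Nc_0+\frac{\rho^2+(\lambda+X_0)^2+\sum_{k\ge1}X_k^2}{2m_1}-\sum_{i\ge2}\frac{\triangle_i}{2m_i}+\sum_{i<j}V_{ij}\big|_{x_1=o}.
\end{equation}
Indeed, for zero potentials this follows by integration by parts in (\ref{Fourier}) on the core $C_0^\infty(Q^N)$, and the potentials are then added as forms. The operators (\ref{fiber}) form a holomorphic family of type (B) \cite{Kato}. For large $c_0$ all $H_D$ and their fibers are bounded below by $1$ and by one half of the corresponding free operators. Put
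$$
T=-H^{-1},\qquad w=e^{-r}.
$$

\begin{Lem}\label{compact}
The fibers of $wT$ are compact. Their norms tend to zero as $|\lambda|\to\infty$ and as $\pi$ leaves finite sets.
\end{Lem}
\begin{proof}
Let $\triangle'=\sum_{i\ge2}\triangle_i$. The operator $w(1-\triangle')^{-1/2}$ in $\cK$ is compact and commutes with $K$, and the fibers of $(1-\triangle')^{1/2}T$ are uniformly bounded. Hence the fibers of $wT$ are uniformly approximated by those of $pwT$, where $p$ is a finite rank projection in $\cK$ commuting with $K$. The fibers $p(\pi)$ have finite rank, and only finitely many are nonzero. Finally, $(\lambda+X_0+i)T(\lambda)$ is uniformly bounded, and $\|pw(\lambda+X_0+i)^{-1}\|\to0$.
\end{proof}

\begin{proposit}\label{RAGE}
The fibers of the projection $P$ onto $\cH^b$ are the projections onto the pure point subspaces of the fibers of $H$. A state is bound as soon as (\ref{bound}) holds with $\limsup_{t\to+\infty}$, or with $\limsup_{t\to-\infty}$, instead of $\sup_t$.
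\end{proposit}
\begin{proof}
Let $P'$ be the projection with these fibers. If $\psi=P'\psi$, the orbit of $\psi$ is precompact in almost every fiber, and (\ref{bound}) follows by dominated convergence. Conversely, if $\psi$ has the one-sided property, so has $\psi'=(1-P')\psi$. By lemma \ref{compact}, the RAGE theorem \cite{RS} and dominated convergence, the time mean of $\|\I(r\le R)e^{-itH}\psi'\|^2$ is zero for every $R$. Hence $\psi'=0$.
\end{proof}

\section{Auxiliary estimates}\label{aux}

\subsection{Cutoffs and local operators}

Below $n\ge3$ is an integer parameter, and $C,L,L_0,L_1,\dots$ are positive constants independent of $n$. A sequence $f_n$ of smooth functions supported in a fixed compact set $J$ is called a {\it cutoff in} $J$ if
$$
|f_n^{(k)}|\le C(Cn)^k,\qquad 0\le k\le n .
$$
There are cutoffs equal to one on any given compact subset of the interior of $J$ (\cite{Hor}, theorem 1.4.2). These bounds are preserved by products, by multiplication by analytic functions or by $e^{itE}$ with $|t|\le Ln$, and by analytic changes of the variable $E$. The same is true for vector functions with $L^2$ bounds on the derivatives. If an operator function $\Gamma$ is analytic near $J$, then $n$ integrations by parts give
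\begin{equation}\label{parts}
\Bigl\|\int e^{-itE}f_n(E)\Gamma(E)\,dE\Bigr\|\le C(Cn/|t|)^n .
\end{equation}

Equip $Q^N$ with the distance $\max_id(x_i,x_i')$. A bounded sequence of operators $Y_n$ is called {\it local} if, for some $L$, we have $\|\I_{S}Y_n\I_{S'}\|\le Ce^{-n}$ for all Borel sets with $\dist(S,S')\ge Ln$. Sums and products of local sequences are local. A local sequence in $\cH_D$ is also local in $\cH$.

For a partition $a$ of the particles into clusters put $H_a=\sum_{D\in a}H_D$ and $T_a=-H_a^{-1}$. If there are at least two clusters, let $d_a$ be the least distance between particles of different clusters.

\begin{Lem}\label{local}
There are bounded operators $B_{ij}$ such that
\begin{equation}\label{diff}
T-T_a=\sum e^{-\kappa d_{ij}}B_{ij}e^{-\kappa d_{ij}},
\end{equation}
where $i,j$ belong to different clusters of $a$. For any cutoff, $f_n(H)$ and $f_n(H_a)$ are local, and for large $L$
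\begin{equation}\label{decouple}
\I(d_a\ge Ln)\bigl(f_n(H)-f_n(H_a)\bigr)=O(e^{-n}).
\end{equation}
\end{Lem}
\begin{proof}
Let $\varphi$ be real and $1$-Lipschitz in each $x_i$. Conjugation by $e^\varphi$ changes the real part of the form of $H_a$ by at most $\sum(2m_i)^{-1}$. Since $c_0$ is large, $e^\varphi T_ae^{-\varphi}$ maps $L^2$ into the Sobolev space $W^{1,2}$, uniformly in $\varphi$, and so does $e^\varphi Te^{-\varphi}$. This is the Combes--Thomas estimate. Now (\ref{diff}) follows from $T-T_a=\sum TV_{ij}T_a$ and condition \ref{pot}.

It follows that $\|e^\varphi e^{isT_a}e^{-\varphi}\|\le e^{C|s|}$, and similarly for $T$. By the Duhamel formula, $\|e^{\kappa d_a}(e^{isT}-e^{isT_a})\|\le Ce^{C|s|}$. We may assume $J\subset(0,\infty)$ and write $f_n(H)=\int h_n(s)e^{isT}ds$, and likewise for $H_a$. By (\ref{parts}) the region $|s|\ge L_1n$ contributes $O(e^{-n})$ for large $L_1$. In the remaining region we use the two bounds above, with $\varphi=\dist(\cdot,S')$, and take $L$ large compared with $L_1$.
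\end{proof}

\subsection{Analytic functions}

The following facts on vector or operator functions go back to S.~Bernstein.

\begin{Lem}\label{Bern}
\begin{enumerate}
\item[(a)] Let a function on $[-\epsilon,\epsilon]^k$ extend holomorphically to $|\theta_j|<2\epsilon$ in each variable, the others being fixed, with a uniform bound. Then it is analytic.
\item[(b)] Let $\zeta\mapsto f(\zeta,\cdot)$ be a holomorphic map of a domain $\mathcal U$ into $L^\infty(J)$, where $J$ is a compact interval. Suppose that for $\zeta$ in some disc the functions $f(\zeta,\cdot)$ extend holomorphically to a fixed neighborhood of $J$ with a uniform bound. Then $f$ is represented by a function holomorphic near $\mathcal U\times J$.
\item[(c)] Let $\|y\|_0\le C\|y\|_1$ and $\|y\|_1\le C\|y\|_0^\beta\|y\|_2^{1-\beta}$ with $\beta>0$, where the norm $\|\cdot\|_1$ is complete and $\|\cdot\|_2$ is lower semicontinuous with respect to $\|\cdot\|_0$. A function on $J$ which is analytic for $\|\cdot\|_0$ and essentially bounded for $\|\cdot\|_2$ is analytic for $\|\cdot\|_1$.
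\end{enumerate}
\end{Lem}
\begin{proof}
A function is analytic near an interval or a cube if and only if its Chebyshev coefficients decrease geometrically. The rate and the constant depend only on the neighborhood and the bound. In (a) the coefficient with index $(p_1,\dots,p_k)$ is $O(q^{\max p_j})$ with $q<1$. In (b) the coefficients are holomorphic and locally uniformly bounded in $\mathcal U$, and decrease geometrically on a disc. By the two constants theorem they do so on every compact subset of $\mathcal U$. In (c) we apply the inequality to the coefficients.
\end{proof}

\subsection{The spreading operator}

The map $\psi\mapsto e^{-\rho u}\psi(\nu a_u)$ identifies $\cH$ with $L^2(\R_u\times\bN;\cK)$. Let $\cL\ge0$ be the left-invariant sub-Laplacian on $\bN$. Its heat kernel is a Schwartz function, and $\|e^{-s\cL}\|_{L^1\to L^2}\le Cs^{-\rho/2}$ \cite{FS}. Put
$$
\Theta=\tfrac12\log\cL,\qquad \ell=-u-\Theta .
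$$
Thus $e^\ell$ is the wavelength along the horosphere through $x_1$. The operator $\ell$ commutes with $r$ and with the action of $\bN A$. For a subsystem it is defined in the same way, using the first particle of that subsystem.

\begin{Lem}\label{spread}
Let $c>0$. For all sufficiently small $\gamma>0$ the following holds uniformly in $y\in Q$ and $R\ge1$.
\begin{enumerate}
\item[(a)] The operator $e^{\gamma\ell}e^{-cd(x_1,y)}$ is bounded.
\item[(b)] There is a measurable function $0\le\eta_R(x_1,y)\le1$, equal to zero for $d(x_1,y)\le R$ and to one for $d(x_1,y)\ge3R+C$, such that $\|e^{\pm\gamma\ell}\eta_Re^{\mp\gamma\ell}\|\le C$.
\end{enumerate}
\end{Lem}
\begin{proof}
By $\bN A$-invariance we may take $y=o$. Writing a point of the ball $B(o,R)$ as a product of $\lceil R\rceil$ elements of the unit ball of $\bN A$, we see that $|u|\le R$ and $|\nu|\le Ce^R$ there. Conversely, these inequalities and the formula $\nu a_u=a_R(\delta_{-R}\nu)a_{u-R}$ give $d(x_1,o)\le3R+C'$.

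Let $\gamma<\min(\rho,1)$. The formula $\cL^{-\gamma/2}=C\int_0^\infty s^{\gamma/2-1}e^{-s\cL}ds$ shows that $\cL^{-\gamma/2}\I(|\nu|\le1)$ is bounded. By scaling, $\|e^{\gamma\ell}\I_{B(o,R)}\|\le Ce^{2\gamma R}$. This gives (a) for $2\gamma<c$.

For (b) put $\eta_R=1-\I(|u|\le R)\eta_0(\delta_{-R}\nu)$, where $\eta_0\in C_0^\infty(\bN)$ equals one on a large ball. By scaling and duality it suffices to prove $\|\cL^{\gamma/2}\eta_0v\|\le C\|\cL^{\gamma/2}v\|$. If $v=\I(\cL\ge1)v$, this follows by interpolation, since $\eta_0$ is bounded in $L^2$ and in the domain of $\cL^{1/2}$. If $v=\I(\cL\le1)v$, then
$$
\|(1+\cL)^{1/2}\eta_0v\|\le C\bigl(\|\I_{\supp\eta_0}v\|+\|\cL^{1/2}v\|\bigr)\le C\|\cL^{\gamma/2}v\|.\qedhere
$$
\end{proof}

\section{Regular subsystems and their wave operators}\label{regular}

Let $P_D$ be the projection onto $\cH_D^b$ and $w_D=e^{-r_D}$. On functions of the energy $E$ we use the time operator $\tau=i\partial/\partial E$. It satisfies $e^{itE}\tau e^{-itE}=\tau+t$. We call the system $D$ {\it regular} if it satisfies the next condition, which will be verified for all systems in section \ref{bands}.

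\begin{Con}\label{reg}
There are a closed countable set $\cT_D\subset[1,\infty)$, a union $O_D$ of components of $\R\setminus\cT_D$, a Hilbert space $\mathfrak h$ and a partial isometry $\cF_D:\cH_D\to L^2(\R;\mathfrak h)$. It has initial space $\I(H_D\notin\cT_D)\cH_D^b$ and final space $L^2(O_D;\mathfrak h)$, and transforms $H_D$ into multiplication by $E$. For every compact $J\subset\R\setminus\cT_D$ and every cutoff $f_n$ in $J$:
\begin{enumerate}
\item[(i)] $e^{\gamma r_D}\I(H_D\in J)P_D$ is bounded for some $\gamma>0$;
\item[(ii)] the measure $w_D(1-P_D)\I(H_D\in dE)w_D$ has a norm analytic density near $J$;
\item[(iii)] $f_n(H_D)P_D$ is local;
\item[(iv)] there is $\alpha>0$ such that for all small $\gamma>0$ and all $v$ supported in $J$
$$
e^{\alpha r_D}e^{-\gamma\ell}\cF_D^*v=\int\mathcal P_\gamma(E)v(E)\,dE,
$$
where $\mathcal P_\gamma(E):\mathfrak h\to\cH_D$ is bounded and analytic near $J$;
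\item[(v)] for every $L_0$ there is $L$ such that $\I(\ell\ge Ln)\cF_D^*f_n\I(|\tau|\le L_0n)=O(e^{-n})$.
\end{enumerate}
\end{Con}

Since $\cT_D$ is countable, $\I(H_D\in\cT_D)\cH_D\subset\cH_D^{pp}$. Hence for a regular system the initial space of $\cF_D$ is $\cH_D^m$, the spectrum of $H_D$ on it is absolutely continuous, and all eigenvalues of $H_D$ lie in $\cT_D$.

{\it From here to the end of section \ref{bands} we assume that all proper subsystems are regular.} For $N=1$ this assumption is empty, $r=0$, and the arguments below apply with no subsystems present.

Fix a proper subsystem $D$ and let $i\in D$, $j\notin D$, $c>0$. If $i_1$ is the first particle of $D$ and $c'=\min(c,\alpha)$, then $e^{-cd_{ij}}\le e^{-c'd_{i_1j}}e^{\alpha r_D}$. We apply (iv) and lemma \ref{spread}(a) with $y=x_j$, and pass to adjoints. This gives the basic formula
\begin{equation}\label{basic}
(\cF_De^{-cd_{ij}}\psi)(E)=\Gamma(E)\psi,
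\end{equation}
where $\Gamma(E):\cH\to\mathfrak h\otimes\cH_{D^c}$ is bounded and analytic on $\R\setminus\cT_D$. In particular, for $v\in C_0^\infty(O_D;\mathfrak h\otimes\cH_{D^c})$ and any self-adjoint $B$ in $\cH_{D^c}$,
\begin{equation}\label{escape}
\|e^{-cd_{ij}}e^{-it(H_D+B)}\cF_D^*v\|=O(t^{-2}).
\end{equation}
Write $H'=H_D+H_{D^c}$ and $T'=-(H')^{-1}$.

\begin{proposit}\label{Cook}
The limits $\Omega_D^\pm=\slim_{t\to\pm\infty}e^{itH}e^{-itH'}\cF_D^*\cF_D$ exist, and their ranges are orthogonal to $\cH^b$. For a cutoff $f_n$ in a compact subset of $\R\setminus\cT_D$ and large $L_0$,
\begin{equation}\label{inout}
\I(\pm\tau\ge L_0n)f_n\cF_D(1-\Omega_D^{\pm*})T^2=O(e^{-n}).
\end{equation}
\end{proposit}
\begin{proof}
We have
$$
\frac d{dt}e^{itH}TT'e^{-itH'}=ie^{itH}(T-T')e^{-itH'}.
$$
By (\ref{diff}) and (\ref{escape}), this is integrable on the vectors $\cF_D^*v$, and $TT'$ may be replaced by $T'^2$ in the limit. The vectors $T'^2\cF_D^*v$ are dense in $\cH_D^m\otimes\cH_{D^c}$, so the limits exist. By (\ref{escape}), $we^{-itH}\Omega_D^\pm\to0$ strongly as $t\to\pm\infty$, which gives the orthogonality.

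Differentiating $n$ times in $E$ and using (\ref{diff}) and (\ref{basic}), we get
\begin{equation}\label{tail}
\|\I(|\tau|\ge s)f_n\cF_D(T-T')\|\le C(Cn/s)^n .
\end{equation}
The first formula of the proof gives, in the weak sense,
$$
\cF_D(T'T-\Omega_D^{\pm*}T^2)=i\int_0^{\pm\infty}\cF_De^{itH'}(T-T')e^{-itH}dt .
$$
Multiply by $\I(\pm\tau\ge L_0n)f_n$. The factor $e^{itH'}$ shifts $\tau$, so the integrand is bounded by (\ref{tail}) with $s=L_0n+|t|$. The integral is therefore $O(e^{-n})$. By (\ref{tail}) we may also replace $T'T$ by $T^2$.
\end{proof}

\section{States that emit no clusters}\label{confinement}

Define the set of thresholds
$$
\cT^0=\bigcup_a\Bigl\{\sum_{D\in a}E_D:\ E_D\in\cT_D\Bigr\},
$$
where $a$ has at least two clusters. It is countable. It is closed because the sets $\cT_D$ are closed and bounded below.

Fix $E_0\in[1,\infty)\setminus\cT^0$ and $0<\delta<1/4$ with $\dist(E_0,\cT^0)>(N+2)\delta$. Put $I=[E_0-\delta,E_0+\delta]$ and $\cH_I=\I(H\in I)\cH$. Let $g_n$ be a cutoff in $[E_0-2\delta,E_0+2\delta]$ equal to one on $I$. For each proper $D$ choose a compact set $J_D\subset(0,\infty)\setminus\cT_D$ and a cutoff $\chi_n^D$ in $J_D$ equal to one on $\{E\in[1,E_0+2\delta]:\dist(E,\cT_D)\ge\delta\}$. By the choice of $\delta$,
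\begin{equation}\label{shell}
g_n(H_a)\prod_{D\in a}\bigl(1-\chi_n^D(H_D)\bigr)=0 .
\end{equation}
Write $\psi_t=e^{-itH}\psi$, and for a given $L_0$ put
$$
q_n(\psi)=\max_D\|\I(|\tau|\ge L_0n)\chi_n^D\cF_D\psi\| ,
$$
the maximum being over proper subsystems. This quantity measures the presence of distant incoming or outgoing bound clusters.

\begin{proposit}\label{conf}
For every $L_0$ there are $L$ and $C$ such that for all unit vectors $\psi\in\cH_I$
\begin{equation}\label{confine}
\|\I(r\ge Ln)\psi\|\le Ce^{-n}+C\sup_{|t|\le Ln}q_n(\psi_t).
\end{equation}
\end{proposit}
\begin{proof}
Write $\phi\approx\phi'$ if $\|\phi-\phi'\|$ is bounded by the right side of (\ref{confine}) with some constants. A relation proved for all $\psi$ may then be applied to $\psi_t$ with $t=O(n)$. For a partition $a$ with at least two clusters, write $\phi\sim\phi'$ if $\I(d_a\ge Ln)(\phi-\phi')\approx0$ for some $L$. Local sequences preserve the relation $\sim$.

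A set of at most $N$ points of diameter at least $NR$ splits into two parts at distance at least $R$. So it suffices to prove $\psi\sim0$ for every $a$. Suppose this is known for all partitions strictly finer than $a$. By the same splitting remark there is $L_1$ such that
\begin{equation}\label{small}
\psi\sim\I(r_D\le L_1n)\psi,\qquad D\in a .
\end{equation}
By (\ref{decouple}), for any fixed $L_2\ge0$,
\begin{equation}\label{flow}
\psi\sim g_n(H_a)e^{-itH_a}\psi_{-t},\qquad t=L_2n .
\end{equation}
We shall prove that $\chi_n^D(H_D)\psi\sim0$ for each $D\in a$. Then (\ref{flow}) with $t=0$ and (\ref{shell}) give $\psi\sim0$.

{\it The unbound part.} Let $Y=\chi_n^D(H_D)(1-P_D)$. It is local by (iii). Hence (\ref{small}) implies $Y\psi\sim\I(r_D\le L_1'n)Y\psi$ with some $L_1'\ge L_1$. Using (\ref{flow}), and (\ref{small}) for $\psi_{-t}$, we obtain
$$
Y\psi\sim\I(r_D\le L_1'n)\,Yg_n(H_a)e^{-itH_a}\,\I(r_D\le L_1n)\psi_{-t}.
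$$
The operator $H_a-H_D$ acts on the other particles, so in estimating the norm we may replace it by an arbitrary real number. By (ii) and (\ref{parts}) the norm is at most $Ce^{2L_1'n}(C/L_2)^n$. Here $C$ and $L_1'$ do not depend on $L_2$. Taking $L_2$ large, we get $Y\psi\sim0$.

{\it The bound part.} Now let $Y=\chi_n^D(H_D)P_D$, $t=L_2n$ with a new $L_2$, and
$$
\phi=Y\psi,\qquad\phi'=g_n(H')e^{-itH'}Y\psi_{-t}.
$$
Take a cutoff $f_n$ in a compact subset of $\R\setminus\cT_D$, equal to one on $J_D$. By the definition of $q_n$, for $s=0$ and $s=-t$,
$$
Y\psi_s\approx\cF_D^*f_nv_s,\qquad v_s=\I(|\tau|\le L_0n)\chi_n^D\cF_D\psi_s .
$$
By (v) there is $L_3$ such that $\phi\approx\I(\ell\le L_3n)\phi$.

Fix $\gamma$ as in (iv) and lemma \ref{spread}. Since $\|\partial_E^kv_{-t}\|\le C(L_0n)^k$, integration by parts in (iv) gives
$$
\|e^{-\gamma\ell}g_n(H')e^{-itH'}\cF_D^*f_nv_{-t}\|\le C(C/L_2)^n .
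$$
Put $L_4=L_3+3/\gamma$ and choose $L_2$ so large that $\phi'\approx\I(\ell\ge L_4n)\phi'$.

On the other hand,
$$
\phi-\phi'=Y\bigl(g_n(H)e^{-itH}-g_n(H')e^{-itH'}\bigr)\psi_{-t}.
$$
Apply (\ref{decouple}) to the partition $\{D,D^c\}$ and use (iii) and (i). Up to $O(e^{-n})$, this vector is supported where the first particle $i_1$ of $D$ lies within a distance $R=L_5n$ of some particle of $D^c$. Thus $\eta\phi\approx\eta\phi'$ for $\eta=\prod_{j\notin D}\eta_R(x_{i_1},x_j)$. The bounds of lemma \ref{spread}(b) do not depend on $R$, so
$$
\I\bigl(\ell\ge(L_3+1/\gamma)n\bigr)\eta\phi\approx0,\qquad
\I\bigl(\ell\le(L_4-1/\gamma)n\bigr)\eta\phi'\approx0 .
$$
These two ranges of $\ell$ cover the line, whence $\eta\phi\approx0$. As $\eta=1$ for $d_a\ge3R+C$, we conclude that $\phi\sim0$.
\end{proof}

\begin{proposit}\label{clustering}
For either sign, a vector orthogonal to $\Ran\Omega_D^\pm$ for all proper $D$ is bound. For every compact $J\subset\R\setminus\cT^0$ the operator $e^{\gamma r}\I(H\in J)P$ is bounded for some $\gamma>0$.
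\end{proposit}
\begin{proof}
Choose $L_0$ as in proposition \ref{Cook} for the cutoffs $\chi_n^D$. Consider the sign $+$; the other case is symmetric. The vectors in question form a closed subspace reducing $H$. Those with spectral support in the countable set $\cT^0$ lie in $\cH^{pp}$. So we may assume that $\psi\in\cH_I$ and $\|\psi\|=1$.

By (\ref{inout}), the part $\tau\ge L_0n$ of $\chi_n^D\cF_D\psi_t$ is $O(e^{-n})$ for all $t$. The part $\tau\le-L_0n$ differs by $O(e^{-n})$ from
$$
\I(\tau\le-L_0n)\chi_n^D\cF_De^{-itH'}\Omega_D^{-*}\psi .
$$
This tends to zero as $t\to+\infty$, because $e^{-itH'}$ shifts $\tau$ by $t$. Now (\ref{confine}) gives $\limsup_{t\to+\infty}\|\I(r\ge Ln)\psi_t\|\le Ce^{-n}$, and $\psi$ is bound by proposition \ref{RAGE}.

If $\psi\in\cH_I$ is a bound unit vector, then $\Omega_D^{\pm*}\psi_t=0$ for both signs. Hence $q_n(\psi_t)\le Ce^{-n}$ for all $t$, and $\|\I(r\ge Ln)\psi\|\le Ce^{-n}$. Covering $J\cap[1,\infty)$ by finitely many intervals $I$ gives the second statement.
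\end{proof}

\section{Analytic continuation of the resolvent}\label{continuation}

We keep $E_0$, $I$ and $J_D$ from the previous section and put $\zeta_0=-1/E_0$. For each proper $D$ choose $0\le\chi_D\in C_0^\infty((0,\infty)\setminus\cT_D)$ equal to one near $J_D$. For small real $\theta$ define the unitary operators
\begin{gather*}
(u_D(\theta)v)(E)=(1+\theta\chi_D'(E))^{1/2}\,v(E+\theta\chi_D(E)),\\
U_D(\theta)=1+\cF_D^*(u_D(\theta)-1)\cF_D .
\end{gather*}
Then $U_DH_DU_D^{-1}=H_D+\theta\Pi_D$, where $\Pi_D=\chi_D(H_D)P_D\ge0$.

These operators do not commute for intersecting subsystems, and their order matters. List the proper subsystems as $D_1,\dots,D_p$ in the order of {\it nondecreasing cardinality}, and put $U(\theta)=U_{D_1}(\theta)\cdots U_{D_p}(\theta)$.

\begin{Lem}\label{distort}
The functions $U_D(\theta)TU_D(\theta)^{-1}$, $U(\theta)TU(\theta)^{-1}$ and $U(\theta)w$ are norm analytic at $\theta=0$.
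\end{Lem}
\begin{proof}
Let $i\in D$, $j\notin D$. By (\ref{basic}), $U_D(\theta)e^{-cd_{ij}}$ is analytic for every $c>0$. Hence so are $U_D(\theta)w$ and
\begin{equation}\label{sandwich}
U_D(\theta)e^{-cd_{ij}}Be^{-cd_{ij}}U_D(\theta)^{-1},
\end{equation}
uniformly for $B$ in a bounded set. Also $U_DT'U_D^{-1}=-(H'+\theta\Pi_D)^{-1}$. Together with (\ref{diff}) this proves the first statement.

Now give each factor $U_k=U_{D_k}(\theta_k)$ its own variable. Let $l>k$; then $D_l\not\subset D_k$. If the two sets are disjoint, $U_k$ and $U_l$ commute. Otherwise $D_l$ contains particles $i\in D_k$ and $j\notin D_k$. The operator $U_l^{\pm1}-1$ is not changed when multiplied on either side by $\I(H_{D_l}\in\supp\chi_{D_l})P_{D_l}$. By (i) it has the form $e^{-\gamma d_{ij}}Be^{-\gamma d_{ij}}$, with $B$ bounded uniformly in real $\theta_l$.

In both cases, by (\ref{sandwich}), $U_kU_l^{\pm1}U_k^{-1}$ extends in $\theta_k$ to a fixed disc with a uniform bound. The factors with $l<k$ stand outside and are unitary. Therefore $U_1\cdots U_pTU_p^{-1}\cdots U_1^{-1}$ and $U_1\cdots U_pw$ satisfy the assumptions of lemma \ref{Bern}(a). It remains to put all $\theta_k$ equal to $\theta$.
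\end{proof}

Let $W_D$ be the derivative of $U_DTU_D^{-1}$ at zero. The derivative of $UTU^{-1}$ is the bounded self-adjoint operator $W=\sum_DW_D$.

\begin{Lem}\label{Mourre}
There are $c_1,C_1>0$ such that $W+C_1(T-\zeta_0)^2+C_1Tw^2T\ge c_1$.
\end{Lem}
\begin{proof}
Otherwise there are unit vectors $\psi_k$ with
$$
(T-\zeta_0)\psi_k\to0,\qquad w\psi_k\to0,\qquad\limsup_k\langle\psi_k,W\psi_k\rangle\le0 ,
$$
and we may assume $\psi_k\in\cH_I$. Since $U_DT-TU_D=\theta W_DU_D+O(\theta^2)$, we have $\limsup_k|\langle\psi_k,W_DU_D\psi_k\rangle|\le C|\theta|$.

Write $W_D=Y_D+R_D$, where $Y_D=T'^2\Pi_D\ge0$ and $R_D$ is the derivative of $U_D(T-T')U_D^{-1}$ at zero. By (\ref{diff}) and (\ref{basic}), $\cF_DR_D$ is given by a smooth operator function of $E$ near $\supp\chi_D$. Hence $(1-U_D^*)R_D=O(\theta)$, and so $R_D(1-U_D)=O(\theta)$. Further, $U_D^*Y_DU_D=Y_D+O(\theta)$, whence
$$
2\re Y_D(1-U_D)=(1-U_D)^*Y_D(1-U_D)+O(\theta).
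$$
Combining these relations, we get, as $k\to\infty$ with $\theta\ne0$ fixed,
$$
\langle\psi_k,W_D\psi_k\rangle=\tfrac12\|Y_D^{1/2}(1-U_D(\theta))\psi_k\|^2+O(\theta)+o(1).
$$
Summation over $D$ shows that, for every $D$,
\begin{equation}\label{tight}
\limsup_k\|Y_D^{1/2}(1-U_D(\theta))\psi_k\|^2\le C|\theta| .
\end{equation}
The projection $\I(H_{D^c}\le s)$ commutes with $U_D$ and $Y_D$, and $\|\I(H_{D^c}>s)\psi_k\|^2\le C/s$. So the left side of (\ref{tight}) still tends to zero with $\theta$ when $Y_D$ is replaced by $\Pi_D$.

Take a smooth $\chi$, equal to one on $J_D$ and supported in the interior of $\{\chi_D=1\}$, and put $v_k=\chi\cF_D\psi_k$. Near $\supp\chi$ the operator $u_D(\theta)$ is a translation. Hence
$$
\lim_{\theta\to0}\limsup_k\|v_k(\cdot+\theta)-v_k\|=0 .
$$
The mean of $\|v_k(\cdot+\theta)-v_k\|^2$ over $|\theta|\le2/n$ is at least $\|\I(|\tau|\ge n)v_k\|^2$. Moreover, $\chi_n^D\cF_D\psi_k=\chi_n^Dv_k$ and
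$$
\|\I(|\tau|\ge L_0n)\chi_n^D\I(|\tau|\le n)\|\le C(C/L_0)^n .
$$
For large $L_0$ we obtain $\lim_n\limsup_kq_n(\psi_k)=0$.

Since $e^{-itH}\psi_k-e^{-itE_0}\psi_k\to0$ locally uniformly in $t$, proposition \ref{conf} gives $\limsup_k\|\I(r\ge Ln)\psi_k\|\le1/2$ for some $n$. This contradicts $w\psi_k\to0$.
\end{proof}

We pass from this estimate to analytic continuation in the spirit of \cite{EMR}. An absorbing term takes the place of the compact remainder used there.

\begin{proposit}\label{cont}
Let $b=(C_1\epsilon)^{1/2}wT$ with small $\epsilon>0$. Then the function
\begin{equation}\label{F}
F(\zeta)=b(T-ib^*b-\zeta)^{-1}b^*,\qquad\im\zeta>0,
\end{equation}
has a norm holomorphic continuation to a neighborhood of $\zeta_0$.
\end{proposit}
\begin{proof}
By lemma \ref{distort}, the functions $U(\theta)b^*$, $bU(\theta)^{-1}$ and $Z(\theta)=U(\theta)(T-ib^*b)U(\theta)^{-1}$ extend to a disc independent of $\epsilon$. We keep the same notation for the extensions. Put
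$$
Z=Z(-i\epsilon)=T-i\epsilon(W+C_1Tw^2T)+O(\epsilon^2).
$$
Suppose $\|(Z-\zeta_0-is)\psi\|\le\epsilon^2$ for some $s\ge0$ and a unit vector $\psi$. The imaginary part of the scalar product with $\psi$ gives
$$
s+\epsilon\langle\psi,(W+C_1Tw^2T)\psi\rangle=O(\epsilon^2).
$$
Thus $s=O(\epsilon)$ and $\|(T-\zeta_0)\psi\|=O(\epsilon)$. Lemma \ref{Mourre} then yields $c_1\epsilon\le O(\epsilon^2)$, which is false for small $\epsilon$. The same argument applies to the adjoint. Hence the ray $\zeta_0+i[0,\infty)$ lies in the resolvent set of $Z$.

For large $\im\zeta$ the identity $F(\zeta)=bU(\theta)^{-1}(Z(\theta)-\zeta)^{-1}U(\theta)b^*$ extends from real $\theta$ to $\theta=-i\epsilon$. Its right side gives the continuation along the ray.
\end{proof}

\section{Bands of bound states}\label{bands}

We now verify condition \ref{reg} for the whole system. Property (i) is contained in proposition \ref{clustering}.

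\subsection{Dispersion laws}

The operator $F(\zeta)$ is invariant. On a compact interval of $\lambda$ and for large $\im\zeta$, its fibers are given by (\ref{F}) with $T(\lambda)$, and so are analytic in $\lambda$. By lemma \ref{Bern}(b), the fibers $F(\zeta,\lambda)$ are jointly holomorphic near $\mathbb D\times\R$, where $\mathbb D$ is a closed disc centered at $\zeta_0$. For real $\lambda$ they are bounded by $\|F(\zeta)\|$.

For $\im\zeta>0$ the fibers are compact and tend to zero as $|\lambda|\to\infty$, by lemma \ref{compact}. By analytic continuation and the two constants theorem this remains true uniformly on $\mathbb D$. The same applies to $F(\zeta,\pi)$. The resolvent identity gives, in every fiber and for $\im\zeta>0$,
\begin{equation}\label{BS}
1-ib(T-\zeta)^{-1}b^*=(1+iF(\zeta))^{-1}.
\end{equation}

Let $\Sigma$ be the set of $(\zeta,\lambda)$ at which $1+iF(\zeta,\lambda)$ is not invertible. Locally it is the zero set of a holomorphic determinant, which for real $\lambda$ does not vanish identically in $\zeta$. Its real points with $\zeta\in\mathbb D$ form a compact set. Call a real point {\it ordinary} if $\lambda\ne0$ and near this point $\Sigma$ is the graph of a holomorphic function $\zeta(\lambda)$, real on the real axis, with $\zeta'\ne0$.

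By the Weierstrass preparation theorem, near any real point $(\zeta_1,\lambda_1)$ the set $\Sigma$ is given by finitely many Puiseux series in $\lambda-\lambda_1$, whose values are distinct for $\lambda\ne\lambda_1$. On a short real interval on either side of $\lambda_1$, each branch is nowhere real, or equals $\zeta_1$ identically, or is real with nonvanishing derivative. Hence all nearby real points of $\Sigma$ with $\zeta\ne\zeta_1$ are ordinary. By compactness, only finitely many real $\zeta\in\mathbb D$ occur at real points which are not ordinary. By the analytic Fredholm theorem, there are also only finitely many real $\zeta\in\mathbb D$ for which some $1+iF(\zeta,\pi)$ is not invertible.

Cover $[1,\infty)\setminus\cT^0$ by a locally finite family of the corresponding open intervals of $E=-1/\zeta$, and add to $\cT^0$ all these exceptional energies $E\ge1$. We obtain a closed countable set $\cT^1$.

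Let $E_1\ge1$ lie outside $\cT^1$ and $\zeta_1=-1/E_1$. There are finitely many $\lambda_j>0$ with $(\zeta_1,\lambda_j)\in\Sigma$, and near them $\Sigma$ consists of graphs $\zeta_j(\lambda)$. For real $\lambda$ near $\lambda_j$ the continuation of $b(T(\lambda)-\zeta)^{-1}b^*$ given by (\ref{BS}) can have a pole near $\zeta_1$ only at $\zeta_j(\lambda)$. By self-adjointness the pole is simple, with residue $-bP_j(\lambda)b^*$. Here $P_j(\lambda)$ is the eigenprojection of $H(\lambda)$ for
$$
\varepsilon_j(\lambda)=-1/\zeta_j(\lambda),\qquad\varepsilon_j'\ne0 .
$$
It has finite rank, since the residue has finite rank and $b$ is injective. By the Cauchy formula $wP_j(\lambda)w$ is analytic in $\lambda$.

After subtraction of these poles, the fibers of $b(T-\zeta)^{-1}b^*$ are holomorphic and uniformly bounded in a fixed disc around $\zeta_1$. For $\lambda$ near $\lambda_j$ this follows from the maximum principle, and for the other fibers from (\ref{BS}). The Stone formula and proposition \ref{RAGE} now give (ii) on an interval $J$ around $E_1$. They also show that the numbers $\varepsilon_j(\lambda)$ are the only eigenvalues of the fibers in $J$. We call the corresponding invariant subspaces of $\I(H\in J)\cH^b$ {\it bands}. Shrinking $J$, we may assume that each $\varepsilon_j$ maps an interval onto $J$.

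Finally, add to $\cT^1$ the point $1$ and a locally finite subset of $[1,\infty)\setminus\cT^1$, so that each remaining interval in $[1,\infty)$ is relatively compact in one such $J$. This defines the closed countable set $\cT$.

By (i), $\|e^{\gamma r}P_j(\lambda)e^{\gamma r}\|$ is essentially bounded, hence bounded by semicontinuity. The three lines theorem gives $\|Y\|\le\|wYw\|^\beta\|e^{\gamma r}Ye^{\gamma r}\|^{1-\beta}$. So $P_j(\lambda)$ is norm analytic by lemma \ref{Bern}(c). It commutes with $M$. Thus its range has an analytic orthonormal basis \cite{Kato}, each vector $\phi_\lambda$ of which lies in one space $p_\sigma\cK$.

For $\alpha>0$ define
$$
\|\phi\|_{(\alpha)}=\|e^{\alpha r}\phi\|+\sup_{k\in K,\,k\ne1}\dist(k,1)^{-\alpha}\|e^{\alpha r}(\varpi(k)-1)\phi\| .
$$
The Killing fields of $K$ have length $O(e^{2R})$ on $B(o,R)$. Hence, for every $R\ge1$,
$$
\|(\varpi(k)-1)\phi\|\le C\dist(k,1)e^{2R}\|\nabla\phi\|+Ce^{-\gamma R}\|e^{\gamma r}\phi\| .
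$$
Optimizing in $R$ and using the H\"older inequality, we find small $\alpha,\beta>0$ with
$$
\|\phi\|_{(\alpha)}\le C\|\phi\|^\beta\bigl(\|\nabla\phi\|+\|e^{\gamma r}\phi\|\bigr)^{1-\beta}.
$$
By (\ref{fiber}), $\|\nabla\phi_\lambda\|$ is bounded. Therefore, by lemma \ref{Bern}(c), $\phi_\lambda$ is analytic in the norm $\|\cdot\|_{(\alpha)}$.

\subsection{Wave functions of a band}

Fix a band $\varepsilon=\varepsilon_j$ and one of its basis vectors $\phi_\lambda\in p_\sigma\cK$. To $\psi\in\cH$ assign the coordinate
\begin{equation}\label{coord}
v(\lambda)=e^{i\lambda\Theta}\langle\phi_\lambda,\hat\psi(\lambda,\cdot)\rangle_\cK\in L^2(\bN).
\end{equation}
The factor $e^{i\lambda\Theta}$ is borrowed from the construction of uniformly bounded representations \cite{KS}, \cite{ACD}. Over each interval of $\R\setminus\cT$, let $\cF\psi$ be the finite collection of all coordinates (\ref{coord}), multiplied by $|\varepsilon'|^{-1/2}$ and regarded as functions of $E=\varepsilon(\lambda)$. We identify the spaces $L^2(\bN)^k$, $k\ge1$, with one space $\mathfrak h$. Then $\cF$ is a partial isometry of the kind required in condition \ref{reg}. It remains to prove (iii)--(v).

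Put $\Phi_\lambda(\nu)=\cE_\lambda(k_0^{-1}\nu)\phi_\lambda$. For a function on $\bN$ write $\Phi^{[u]}(\nu)=e^{-2\rho u}\Phi(\delta_{-u}\nu)$. Since $k_0^{-1}\nu a_u=a_{-u}k_0^{-1}\delta_{-u}\nu$,
\begin{equation}\label{wave}
\cE_\lambda(k_0^{-1}\nu a_u)\phi_\lambda=e^{(\rho-i\lambda)u}\Phi_\lambda^{[u]}(\nu).
\end{equation}
So the adjoint of (\ref{coord}), with values in $L^2(\R\times\bN;\cK)$, is
\begin{equation}\label{Poisson}
(\mathcal Jv)(u)=\int\mu_\sigma(\lambda)^{1/2}\bigl(e^{-i\lambda(\Theta+u)}v(\lambda)\bigr)*\Phi_\lambda^{[u]}\,d\lambda ,
\end{equation}
where $*$ is the convolution on $\bN$. Choose $h>0$ with $0<h\lambda<\pi$ on the closure of the interval of $\lambda$, and put
$$
s_p(\lambda)=\frac{\sin((p+1)h\lambda)}{\sin h\lambda},\qquad(\mathsf S\psi)(u)=\psi(u+h).
$$
The operator $\mathsf S$ is unitary, commutes with $r$, and satisfies $\ell\mathsf S=\mathsf S(\ell+h)$.

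\begin{Lem}\label{series}
There are $\gamma_0>0$ and operators $\mathfrak f(\lambda):L^2(\bN)\to\cH$ such that $e^{\alpha r}e^{\gamma_0|\ell|}\mathfrak f(\lambda)$ is bounded and analytic in $\lambda$, and
\begin{equation}\label{expansion}
\mathcal Jv=\sum_{p\ge0}\mathsf S^p\int s_p(\lambda)\mathfrak f(\lambda)v(\lambda)\,d\lambda .
\end{equation}
The series converges in the norm $\|e^{-\gamma\ell}\cdot\|$ for $0<\gamma\le\gamma_0$.
\end{Lem}
\begin{proof}
In the estimates $\lambda$ ranges over a small complex neighborhood of its interval, and $\cK$ carries the norm $\|e^{\alpha r}\cdot\|$, which is preserved by $\varpi(K)$.

For $|\nu|=1$ the Bruhat decomposition gives $k_0^{-1}\nu=\nu_1ma_s\bar\nu$, with $\nu_1\in\bN$, $m\in M$, and $\bar\nu$ in the opposite nilpotent group. All factors are continuous in $\nu$. Then
$$
\Phi_\lambda(\delta_t\nu)=e^{(\rho+i\lambda)(s-2t)}\cE_\lambda(a_t\bar\nu a_{-t})\varpi(m)^{-1}\phi_\lambda .
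$$
As $t\to+\infty$, the element $a_t\bar\nu a_{-t}$ lies within $O(e^{-t})$ of the identity. Since $\|\phi_\lambda\|_{(\alpha)}$ is bounded,
\begin{equation}\label{asympt}
\Phi_\lambda(\delta_t\nu)=e^{(\rho+i\lambda)(s-2t)}\bigl(\varpi(m)^{-1}\phi_\lambda+O(e^{-\alpha t})\bigr).
\end{equation}
The leading term cancels in $\tilde\Phi_\lambda=\Phi_\lambda-e^{-2i\lambda h}\Phi_\lambda^{[h]}$, so $\tilde\Phi_\lambda=O((1+|\nu|)^{-2\rho-\alpha/2})$. The function $\Psi_\lambda=\tilde\Phi_\lambda-\tilde\Phi_\lambda^{[h]}$ has the same decay and zero integral. It is locally H\"older continuous under left and right translations, with constants of polynomial growth in $|\nu|$. Splitting the integral at a large radius, we see that it is H\"older continuous in $L^1$ under both translations.

Let $C_\lambda v=v*\Psi_\lambda$. The operator $s\cL e^{-s\cL}$ is the convolution with a dilate of a Schwartz function with zero integral. We use this cancellation and the $L^1$ continuity of $\Psi_\lambda$ for $s\le1$, and the cancellation and decay of $\Psi_\lambda$ for $s\ge1$. The Young inequality gives, with some $\beta>0$,
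$$
\|s\cL e^{-s\cL}C_\lambda\|+\|C_\lambda s\cL e^{-s\cL}\|\le C\min(s,1/s)^\beta .
$$
Hence $\|\I(k\le\Theta<k+1)C_\lambda\I(l\le\Theta<l+1)\|\le Ce^{-\beta(|k|+|l|)}$ for integers $k,l$. So $e^{\gamma_0|\Theta|}C_\lambda e^{\gamma_0|\Theta|}$ is bounded for $\gamma_0=\beta/2$. Define
$$
(\mathfrak f(\lambda)v)(u)=\mu_\sigma(\lambda)^{1/2}\bigl(e^{-i\lambda(\Theta+u)}v\bigr)*\Psi_\lambda^{[u]} .
$$
By dilation, for $|\im\lambda|\le\gamma_0/2$,
$$
\|e^{\alpha r}e^{\gamma_0|\ell|}\mathfrak f(\lambda)v\|_{\cH}^2\le C\int\|e^{-\gamma_0|\Theta+u|/2}v\|^2du=C'\|v\|^2 .
$$
This bounded family is weakly holomorphic, hence holomorphic.

Now let $\lambda$ be real and put $\mathsf D\Phi=e^{-i\lambda h}\Phi^{[h]}$. Then $\Psi_\lambda=(1-2\mathsf D\cos h\lambda+\mathsf D^2)\Phi_\lambda$, and $\mathsf D$ has norm $e^{-2\rho h}<1$ on bounded functions. Therefore
\begin{equation}\label{inversion}
\Phi_\lambda=\sum_{p\ge0}s_p(\lambda)e^{-i\lambda hp}\Psi_\lambda^{[ph]}
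\end{equation}
uniformly. If $e^{-i\lambda\Theta}v$ is smooth and compactly supported in $(\lambda,\nu)$, substitution in (\ref{Poisson}) gives (\ref{expansion}) pointwise. For such $v$ the series also converges in $\cH$, by integration by parts in $\lambda$. These $v$ are dense, $e^{-\gamma\ell}$ is closed, and $\|e^{-\gamma\ell}\mathsf S^p\mathfrak f(\lambda)\|\le Ce^{-\gamma hp}$. The general case follows.
\end{proof}

The series $\sum_ps_p(\lambda)e^{\alpha r}e^{-\gamma\ell}\mathsf S^p\mathfrak f(\lambda)$ converges in norm for small $|\im\lambda|<\gamma$. This proves (iv).

To prove (v), apply (\ref{expansion}) to a coordinate of $f_n\I(|\tau|\le L_0n)v$, $\|v\|=1$, written as a function of $\lambda$. Its derivatives of order $k\le n$ have $L^2$ norm at most $C(Cn)^k$. Integrating by parts, we bound the $p$-th term by $C(Cn/p)^n$. So the terms with $p\ge L_1n$ contribute $O(e^{-n})$ for large $L_1$. Each of the other terms has norm at most $Ce^{-\gamma_0(L-hL_1)n}$ on the range of $\I(\ell\ge Ln)$. Taking $L$ large, we obtain (v).

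For (iii), consider the restriction of $f(H)$ to one band, extended by zero, where $f$ is smooth and supported in one interval of $\R\setminus\cT$. This operator is invariant. Its kernel is an operator in $\cK$ whose norm depends only on $s=d(x_1,x_1')$, and we compute it at the pair $(a_{-s},1)$. By (\ref{Fourier}), (\ref{wave}) and (\ref{inversion}) it equals
\begin{equation}\label{kernel}
k(s)=e^{-\rho s}\sum_{p\ge0}\int f(\varepsilon(\lambda))s_p(\lambda)y_\lambda(s-ph)\,d\lambda,
\end{equation}
where, with a finite sum over the basis vectors of the band,
$$
y_\lambda(s)=\sum\mu_\sigma(\lambda)e^{i\lambda s}\int_\bN\Psi_\lambda^{[-s]}(\nu)\otimes\overline{\Phi_{\bar\lambda}(\nu)}\,d\nu .
$$
This function is holomorphic in $\lambda$ and is $O(e^{-\gamma|s|})$ for some $\gamma>0$. For $s\ge0$ this follows from the cancellation and decay of $\Psi_\lambda$, since $\Phi_{\bar\lambda}$ is bounded and H\"older continuous at the identity. For $s\le0$ it follows from the Schwarz inequality, since $\Phi_{\bar\lambda}\in L^2$ by (\ref{asympt}) and $\|\Psi_\lambda^{[-s]}\|_{L^2}\le Ce^{\rho s}$.

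A sphere of radius $s$ has area $O(e^{2\rho s})$. The mean of $e^{\rho u}$ over it is at most $C(1+s)e^{-\rho s}$ times the value at the center, by the standard bound on the spherical function \cite{Knapp}. Apply the Schur test with the weight $e^{\rho u}$. The part of our operator with $d(x_1,x_1')$ in a set $S$ then has norm at most
\begin{equation}\label{Schur}
C\int_S(1+s)e^{\rho s}\|k(s)\|\,ds .
\end{equation}
For $f=f_n$ the $p$-th term of the sum in (\ref{kernel}) is at most $C\min(1,(Cn/p)^n)e^{-\gamma|s-ph|}$, by (\ref{parts}). So (\ref{Schur}) is $O(e^{-n})$ for $S=[Ln,\infty)$ and large $L$. By (i) we may insert $\I(r\le Ln)$ on both sides of $f_n(H)P$ with the same error. Then all particles are displaced by $O(n)$, which proves (iii).

The induction is complete. We collect what has been proved.

\begin{theore}\label{structure}
Under condition \ref{pot} every system is regular. In particular, there is a closed countable set $\cT$, containing all eigenvalues of $H$, with the following property. For every compact interval $J\subset\R\setminus\cT$, the bound states with energy in $J$ decrease exponentially in the diameter $r$ and form a finite orthogonal sum of bands. On each band $H$ is the multiplication by a real analytic function $\varepsilon(\lambda)$ of the total momentum, with $\varepsilon'\ne0$.
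\end{theore}

\section{Asymptotic completeness}\label{completeness}

\begin{Def}
A channel $\mathfrak a$ is a partition $a$ of the particles into one or more clusters, at most one of which is marked. The projection $P_{\mathfrak a}$ is the tensor product of the projections onto $\cH_D^{pp}$ for the marked cluster and onto $\cH_D^m$ for the unmarked ones.
\end{Def}

\begin{theore}\label{main}
Let $Q$ be a noncompact non-Euclidean two-point homogeneous space, let $N$ and the masses be arbitrary, and let the potentials satisfy condition \ref{pot}. Then all wave operators
$$
\Omega_{\mathfrak a}^\pm=\slim_{t\to\pm\infty}e^{itH}e^{-itH_a}P_{\mathfrak a}
$$
exist, and
$$
\bigoplus_{\mathfrak a}\Ran\Omega_{\mathfrak a}^+=\cH=\bigoplus_{\mathfrak a}\Ran\Omega_{\mathfrak a}^- .
$$
The operator $H$ has no singular continuous spectrum, and the closure of the set of its eigenvalues is countable.
\end{theore}
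\begin{proof}
We use induction on $N$. The two channels with a single cluster have $\Omega_{\mathfrak a}^\pm=P_{\mathfrak a}$ and together give $\cH^b$. This settles the case $N=1$.

Any other channel has a proper unmarked cluster $D$. The remaining clusters form a channel $\mathfrak a'$ of the system $D^c$. By theorem \ref{structure}, proposition \ref{Cook} and the chain rule, the limit exists and
$$
\Omega_{\mathfrak a}^\pm=\Omega_D^\pm(1\otimes\Omega_{\mathfrak a'}^\pm).
$$
By the induction hypothesis the ranges of $\Omega_{\mathfrak a'}^\pm$ span $\cH_{D^c}$. Hence the ranges of the $\Omega_{\mathfrak a}^\pm$ span $\cH^b$ and all spaces $\Ran\Omega_D^\pm$. By proposition \ref{clustering} their span is dense in $\cH$.

It remains to check orthogonality. Different channels with the same partition have orthogonal projections $P_{\mathfrak a}$ and the same $H_a$, so their ranges are orthogonal. If the partitions differ, some pair $i,j$ lies in one cluster for one channel and in two clusters for the other. In the first channel the states $e^{-itH_a}P_{\mathfrak a}\psi$ are concentrated at bounded $d_{ij}$ uniformly in $t$, by (\ref{bound}). In the second channel one of the two clusters is unmarked, and by (\ref{escape}) the states leave every region of bounded $d_{ij}$. So the scalar products tend to zero.

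Finally, $H_a$ is absolutely continuous on $\Ran P_{\mathfrak a}$ whenever there is an unmarked cluster. The only other channel gives $\cH^{pp}$. The eigenvalues lie in $\cT$ by theorem \ref{structure}.
\end{proof}

\begin{Rem}
The resting cluster in (\ref{AC}) cannot be omitted. Take two particles on the Lobachevski plane with $V=-g(\coth d-1)$. For a discrete series $\pi$ the space $\cK_\pi$ is nonzero, since $\cK$ contains all characters of $K$. As in lemma \ref{compact}, the potential is relatively form compact in this fiber. By the variational principle $H(\pi)$ has an eigenvalue for large $g$, and it is an eigenvalue of $H$ of infinite multiplicity. Such a pair stays in place forever, which is impossible in Euclidean space.
\end{Rem}

\begin{Rem}
The exponential decrease in condition \ref{pot} is essential for the analytic arguments above. We make no claim for potentials with power decrease.
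\end{Rem}

\section{Mass center of a bound cluster}\label{centermass}

Two properties of the Euclidean mass center were singled out in \cite{Sh1}: its variables separate from the others, and it moves uniformly. On a curved space both fail for a point dividing the distance between two particles in a fixed ratio. For moving bound states both have spectral substitutes.

The first one is theorem \ref{structure}. The variables $(\lambda,\nu)$ describe the motion of the cluster as a whole, and the finite dimensional range of $P_j(\lambda)$ describes its internal state. On a band the dynamics is the multiplication by $e^{-it\varepsilon(\lambda)}$. In contrast to the Euclidean case, the internal state may depend on $\lambda$, and $\varepsilon$ need not be quadratic.

The second one is that the cluster recedes from its initial position with the constant speed $|\varepsilon'(\lambda)|$.

\begin{proposit}
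Let $P_\varepsilon$ be the projection onto a band over an interval $J$ of $\R\setminus\cT$, and let $f\in C_0^\infty(J)$. Suppose that $0<v_-<|\varepsilon'(\lambda)|<v_+$ whenever $\varepsilon(\lambda)\in\supp f$. Then, up to an operator of norm $O(|t|^{-k})$ for every $k$, the kernel of $e^{-itH}f(H)P_\varepsilon$ is supported in the region
$$
v_-|t|\le d(x_1,x_1')\le v_+|t| .
$$
\end{proposit}
\begin{proof}
Choose $v'_\pm$ with $v_-<v_-'<|\varepsilon'|<v_+'<v_+$ on the support, and apply (\ref{kernel}) to the function $e^{-itE}f(E)$. If $(p+1)h\notin[v_-'|t|,v_+'|t|]$, the phases $\pm(p+1)h\lambda-t\varepsilon(\lambda)$ have derivatives of size at least $c(p+|t|)$. The $p$-th term is then $O((p+|t|)^{-k})e^{-\gamma|s-ph|}$ for every $k$. For the other $p$, large $|t|$ and $s\notin[v_-|t|,v_+|t|]$, we have $|s-ph|\ge c(s+|t|)$. The statement follows from (\ref{Schur}).
\end{proof}

Since the cluster is exponentially localized, any of its particles has the same asymptotic speed. So has any point of their convex hull, and in particular each of the three mass centers compared in \cite{Sh1}.

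\end{document}
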